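\documentclass[reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\h}{\operatorname{h}}
\newcommand{\hh}{\widehat{\h}}
\newcommand{\m}{\operatorname{m}}
\newcommand{\geo}{{\rm geo}}
\newcommand{\ari}{{\rm ar}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\trop}{\operatorname{trop}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\dd}{\,{\rm d}}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}[defn]{Remark}
\newtheorem{exmpl}[defn]{Example}
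\theoremstyle{plain}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{cor}[defn]{Corollary}

\begin{document}

\title[A uniform specialization theorem]{A uniform and explicit specialization theorem for abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the Mordell--Weil group of an abelian variety over
$\Qbar(t)$ specializes injectively at every parameter whose height
exceeds an explicit bound. This bound depends only on the dimension and
on the set of bad fibres, and it is linear in the height of this set.
It follows from a uniform version of Tate's theorem on the variation of
the canonical height, in which the constant term is Moriwaki's height of
the section. We also bound this last height linearly by the geometric
one when some fibre has no abelian part, and we treat elliptic surfaces
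over curves of any genus.
\end{abstract}

\maketitle

\section*{Introduction}

In \cite{Ner52}, N\'eron showed that the Mordell--Weil group of an
abelian variety over $\Q(t_{1},\dots,t_{n})$ injects into that of many
of its specializations. For families over a curve with no constant part,
Silverman proved that the parameters where injectivity fails have
bounded height \cite{Sil83}. His theorem is a basic tool in the study of
ranks and of unlikely intersections.

This theorem rests on the variation of the N\'eron--Tate height. Let
$\Sigma\subset\P^{1}(\Qbar)$ be a set of $s\ge1$ points and $A$ an
abelian variety of dimension $g$ over $\Qbar(t)$ with good reduction
outside $\Sigma$, equipped with an ample symmetric line bundle. A point
$P\in A(\Qbar(t))$ has a canonical height $\hh_{\geo}(P)$ for the usual
places of this function field. By results of Tate \cite{Tat83} for $g=1$
and of Green \cite{Gre89} in general, its values at the algebraic points
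$b\notin\Sigma$ satisfy
\begin{equation}\label{eq:tate}
\hh(P(b))=\hh_{\geo}(P)\h(b)+O_{A,P}(1),
\end{equation}
see \cite{BHJ17,Car21,DM20} for other proofs and refinements.

The error term in \eqref{eq:tate} depends on the coordinates of $P$. So
do the explicit estimates for a single section in \cite{Ing21}. As a
result, Silverman's bound depends on a system of generators of the
Mordell--Weil group, which is usually the object that one is trying to
find. Criteria avoiding generators are known for elliptic curves over
$\Q(t)$ with rational $2$-torsion \cite{GT15,Sto17}, see \cite{Bil21} for
a discussion of this problem. Masser's theorem \cite{Mas89} applies in
general, but it counts the exceptional parameters without locating them.

The field $\Qbar(t)$ carries a second kind of height, introduced by
Moriwaki \cite{Mor00}, that measures the coefficients of a section
instead of its degree. Burgos Gil, Philippon and Sombra expressed such
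heights as integrals of local heights, which are of Mahler measure type
for the canonical metric on the projective line \cite{BPS16}. We denote
by $\hh_{\ari}$ the corresponding canonical height on $A$.

In this paper, we show that $\hh_{\ari}(P)$ is the constant term of
\eqref{eq:tate}, and that the remaining error is controlled by $g$ and
$\Sigma$ alone. Set $\h(\Sigma)=\sum_{\sigma\in\Sigma}\h(\sigma)$ and
\begin{equation}\label{eq:C}
C=20\,g\,s\,\big(\h(\Sigma)+s+70\,e\,g^{2}\big),
\end{equation}
where $e\le6^{g}$ is the largest ramification index needed to obtain
semistable reduction at a point of $\Sigma$. We prove that, for all $P$
and all $b\notin\Sigma$,
\begin{equation}\label{eq:main}
-C\,\hh_{\geo}(P)\le\hh(P(b))-\hh_{\geo}(P)\h(b)-\hh_{\ari}(P)
\le\log(2)\,\hh_{\geo}(P)
\end{equation}
(Theorem \ref{thm:main}). Hence \emph{the whole group $A(\Qbar(t))$
specializes injectively as soon as $\h(b)>C$} (Corollary
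\ref{cor:inj}). Neither generators nor equations for $A$ enter in this
bound, and its linear growth in $\h(\Sigma)$ cannot be improved. Note
that infinitely many abelian varieties without constant part can share
the same $g$ and $\Sigma$ \cite{Fal83}, so that even the existence of a
common bound does not follow from \cite{Sil83}.

This has three further consequences. We obtain explicit injective
specializations in any number of variables (Corollary \ref{cor:several}).
When some fibre of the N\'eron model has no abelian part, as happens for
every non-constant elliptic curve, we show that
$\hh_{\ari}(P)\le C\,\hh_{\geo}(P)$ for all $P$ (Theorem
\ref{thm:upper}). Under the same hypothesis, we give an explicit
specialization theorem over base curves of any genus (Theorem
\ref{thm:curve}). We do not know whether this hypothesis can be replaced
by the absence of a constant part. Nor do we settle Zhang's conjecture on
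specializations of small height \cite{Zha98}.

To prove \eqref{eq:main}, we bound at each place $v$ the oscillation of a
local potential attached to $P$. On a punctured disc, this potential is
governed by a positive definite matrix of harmonic functions. Its
oscillation is then at most $\hh_{\geo}(P)$ times a quantity depending
only on $A$, that we call the \emph{depth} of the disc
(\S~\ref{sec:disc}). The main point is that the sum of the depths over
all places is bounded in terms of the radii of the discs. This comes from
the product formula, applied to the Fourier coefficients of theta
functions (\S~\ref{sec:depth}). Two ideas at the finite places are
borrowed. The splitting of covers over small discs is due to Dwork and
Robba \cite{DR79}, and the use of $\ell$-adic monodromy to control the
reduction type over a punctured disc is found in the work of Oswal,
Shankar and Zhu \cite{OSZ23}.

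\section{Geometric and arithmetic heights of a section}
\label{sec:heights}

In this section, we define the heights in \eqref{eq:main} and we write
the middle term of this inequality as a sum over the places of a number
field.

Let $\Sigma$ be as above, $U=\P^{1}\setminus\Sigma$, and $\cA\to U$ the
abelian scheme of relative dimension $g\ge1$ with generic fibre $A$. Let
$L$ be a relatively ample symmetric line bundle on $\cA$, rigidified
along the zero section. We denote by $\h$ the absolute logarithmic Weil
height, with $\h(\infty)=0$, and by $\hh$ the N\'eron--Tate height
defined by $L$ on the fibres.

For $a\in\P^{1}$, let $e_{a}$ be the least positive integer such that $A$
has semistable reduction after extracting an $e_{a}$-th root of a local
parameter at $a$, and set $e=\max_{a}e_{a}$. The integer $e_{a}$ is the
least common multiple of the orders of the eigenvalues of the local
monodromy. The distinct orders $n_{i}$ satisfy
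$\sum_{i}\varphi(n_{i})\le2g$, and $n\le6^{\varphi(n)/2}$ for all $n$.
Hence $e\le6^{g}$.

We work over a number field $K$, that we enlarge when needed. Its places
$v$ extend the usual absolute values of $\Q$ and have weights
$n_{v}=[K_{v}:\Q_{v}]/[K:\Q]$. We put $\epsilon_{v}=1$ if $v$ is
Archimedean and $\epsilon_{v}=0$ otherwise. Analytic spaces are taken
over the completed algebraic closure $\C_{v}$, in the sense of Berkovich
when $v$ is finite. For $a\in\C_{v}$ and $r>0$, we denote by $\mu_{a,r}$
the uniform probability measure on the circle $|t-a|_{v}=r$ if $v$ is
Archimedean, and the Dirac measure at the Gauss point of the disc
$|t-a|_{v}\le r$ otherwise.

\begin{defn}
The \emph{geometric} and \emph{arithmetic heights} of a point of a
projective space over $K(t)$, given by coprime polynomials $F_{i}$, are
\[
\h_{\geo}=\max_{i}\deg(F_{i}),\qquad
\h_{\ari}=\sum_{v}n_{v}\int\log\max_{i}|F_{i}|_{v}\dd\mu_{0,1}.
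\]
We denote by $\hh_{\geo}$ and $\hh_{\ari}$ the canonical heights on
$A(\Qbar(t))$ obtained from these and from $L$ by Tate's limit process.
\end{defn}

The arithmetic height is Moriwaki's height for the canonical metric on
$\cO(1)$, see \cite[\S\S~1 and 4]{BPS16}. Both canonical heights are
nonnegative, quadratic in the point and linear in $L$.

All our inequalities are homogeneous in $L$ and in $P$. Hence we may
assume that $L$ is the fourth power of an ample symmetric line bundle,
and so very ample and normally generated on the fibres. We also fix a
section $P$, we assume that it meets the identity component of every
fibre of the N\'eron model, and we set
\[
D=\hh_{\geo}(P).
\]

Let $\theta_{i}$ be a finite family of generators of the $\cO(U)$-module
$H^{0}(\cA,L)$. Put $f_{\sigma}=1/(t-\sigma)$ for $\sigma\ne\infty$,
$f_{\infty}=t$, and
$\lambda_{v}=\max_{\sigma\in\Sigma}\log^{+}|f_{\sigma}|_{v}$. Under the
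isomorphism $[2]^{*}L\simeq L^{4}$, the sections $[2]^{*}\theta_{i}$ are
quartic forms in the $\theta_{i}$, with coefficients in $\cO(U)$ and no
common zero on $\cA$. By the Nullstellensatz and Tate's telescoping sum,
there are $c\ge0$ and $c_{v}\ge0$, with $c_{v}=0$ for almost all $v$,
such that the canonical metric of $L$ satisfies
\begin{equation}\label{eq:ST}
\Big|\log\max_{i}\|\theta_{i}(x)\|_{v}\Big|\le c\,\lambda_{v}(b)+c_{v}
\end{equation}
for every point $x$ of the analytic fibre over any point $b$ of $U$.

Choose a generator $\xi$ of $P^{*}L$ on $U$. Write
$\theta_{i}(2^{k}P)=f_{k,i}\,\xi^{4^{k}}$ with $f_{k,i}\in\cO(U)$. By
\eqref{eq:ST},
\begin{equation}\label{eq:approx}
\Big|\log\|\xi\|_{v}+4^{-k}\log\max_{i}|f_{k,i}|_{v}\Big|
\le4^{-k}(c\,\lambda_{v}+c_{v}).
\end{equation}
Set $a_{\sigma,k}=-\min_{i}\ord_{\sigma}(f_{k,i})$. Comparing
\eqref{eq:approx} for $k$ and $k+1$ near $\sigma$, we see that
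$4^{-k}a_{\sigma,k}$ converges to a real number $a_{\sigma}$, with error
at most $3c\,4^{-k}$. We define the \emph{local potential} of $P$ and its
means by
\[
\psi_{v}=-\log\|\xi\|_{v}+\sum_{\sigma\in\Sigma\setminus\{\infty\}}
a_{\sigma}\log|t-\sigma|_{v},\qquad
m_{v}(a,r)=\int\psi_{v}\dd\mu_{a,r}.
\]
We also put $m_{v}(a,0)=\lim_{r\to0}m_{v}(a,r)$, which equals
$\psi_{v}(a)$ for $a\notin\Sigma$, and
\[
E_{v}=\psi_{v}-D\log^{+}|t|_{v}-m_{v}(0,1).
\]

\begin{prop}\label{prop:potential}
With notation as above, the following holds.
\begin{enumerate}
\item\label{it:o} Near a finite point $\sigma\in\Sigma$, we have
$\psi_{v}=o(\log|t-\sigma|_{v})$.
\item\label{it:slope} The mean $m_{v}(a,r)$ is a nondecreasing convex
function of $\log r$, with slopes at most $D$.
\item\label{it:shift} If $|a-a'|_{v}\le r$, then
$|m_{v}(a,r)-m_{v}(a',r)|\le\epsilon_{v}\log(2)D$.
\item\label{it:sum} The function $E_{v}$ does not change when the
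coordinate $t$ is replaced by $1/t$. Moreover
$\hh_{\ari}(P)=\sum_{v}n_{v}m_{v}(0,1)$ and, for $b\in U(K)$,
\[
\hh(P(b))-D\h(b)-\hh_{\ari}(P)=\sum_{v}n_{v}E_{v}(b).
\]
\end{enumerate}
\end{prop}

\begin{proof}
The functions
$F_{k,i}=f_{k,i}\prod_{\sigma\ne\infty}(t-\sigma)^{a_{\sigma,k}}$ are
coprime polynomials giving the point $2^{k}P$. If $d_{k}$ denotes their
maximal degree, then $4^{-k}d_{k}\to D$. By \eqref{eq:approx},
\begin{equation}\label{eq:approx2}
\Big|\psi_{v}-4^{-k}\log\max_{i}|F_{k,i}|_{v}\Big|\le
4^{-k}\Big(c\,\lambda_{v}+c_{v}+3c\sum_{\sigma\ne\infty}
\big|\log|t-\sigma|_{v}\big|\Big).
\end{equation}
Since $k$ is arbitrary, this gives \eqref{it:o}. The right-hand side is
integrable for each $\mu_{a,r}$. So it is enough to prove
\eqref{it:slope} and \eqref{it:shift} for $\log\max_{i}|F_{k,i}|_{v}$,
with $d_{k}$ in place of $D$. If $v$ is finite, these are properties of
Gauss norms. If $v$ is Archimedean, the Riesz representation shows that
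the mean of this function is, up to a constant, the integral of
$x\mapsto\log\max(r,|x-a|)$ against a positive measure of mass $d_{k}$.
Both statements follow.

For almost all $v$, the integral against $\mu_{0,1}$ of the right-hand
side of \eqref{eq:approx2} is zero. This gives the formula for
$\hh_{\ari}(P)$. We have $\hh(P(b))=\sum_{v}n_{v}\psi_{v}(b)$ for
$b\ne\infty$ by the product formula, which gives the last identity.
Finally, $E_{v}$ is the limit of
\[
4^{-k}\Big(\log\max_{i}|F_{k,i}|_{v}-d_{k}\log^{+}|t|_{v}
-\int\log\max_{i}|F_{k,i}|_{v}\dd\mu_{0,1}\Big).
\]
This expression is invariant under the change of coordinate, which also
takes care of $b=\infty$.
\end{proof}

\section{Abelian schemes over a punctured disc}\label{sec:disc}

In this section, we bound the oscillation of the local potential on a
disc (Proposition \ref{prop:drop}). We fix a place $v$ and a point $a$ of
the affine line, algebraic over $K_{v}$, that may or may not belong to
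$\Sigma$. We set $z=t-a$.

If $v$ is Archimedean, put $e'=e_{a}$ and $\varpi_{v}=0$. If $v$ lies
over a prime $p$, put $\ell=3$ when $p\ne3$ and $\ell=5$ when $p=3$, and
\[
e'=e_{a}\ell,\qquad
\varpi_{v}=-2e\ell\log\big|\#\GL_{2g}(\F_{\ell})\big|_{v}.
\]
Thus $\varpi_{v}\ge0$ vanishes for almost all $v$, and
\begin{equation}\label{eq:wild}
\sum_{v}n_{v}\varpi_{v}\le8eg^{2}(3\log3+5\log5)\le100\,e\,g^{2}.
\end{equation}

Let $R\in|\C_{v}^{\times}|$ be such that the punctured disc
$0<|z|_{v}<R$ does not meet $\Sigma$. We parameterize this disc by
$z=z_{0}w^{e'}$, with $z_{0}$ algebraic over $K_{v}$ and $|z_{0}|_{v}=R$.
Here $w$ ranges over the open unit disc $\Delta$, and we write
$\Delta^{*}=\Delta\setminus\{0\}$.

\begin{defn}
Such a radius $R$ is \emph{admissible} at $a$ if $v$ is Archimedean, or
if $v$ is finite and $\cA[\ell]$ is constant over $\Delta^{*}$.
\end{defn}

The next lemma is a variant of the results in \cite{DR79}.

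\begin{lem}\label{lem:split}
If the punctured disc of radius $R$ does not meet $\Sigma$, then
$R\exp(-\varpi_{v})$ is admissible.
\end{lem}

\begin{proof}
We may assume that $v$ is finite. The $e_{a}$-th power $\gamma$ of the
local monodromy satisfies $(\gamma-1)^{2}=0$, and so $\gamma^{\ell}$ is
trivial modulo $\ell$. Hence the Galois cover trivializing $\cA[\ell]$
extends to an \'etale cover of $\Delta$. We have to show that it splits
over $|w|_{v}<r$, with $r=|\#\GL_{2g}(\F_{\ell})|_{v}^{2}$. Exhausting
$\Delta$ by closed discs and rescaling, we may assume that it is \'etale
over the closed unit disc.

Let $k$ be the completed residue field of the Gauss point, and $k'$ that
of a point above it. Let $w_{0}$ be a generic point of the disc, with
values in a complete algebraically closed extension of $k'$. Taylor
expansion embeds $k$ in the ring of analytic functions on
$|w-w_{0}|<1$. By Hensel's lemma, this embedding extends to the maximal
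unramified subextension of $k'/k$. The value group of $k$ is divisible,
and so the rest of $k'/k$ is a tower of Kummer extensions of degree $p$,
say of length $j$.

Suppose that one field of this tower embeds in the functions on
$|w-w_{0}|<\rho$. A nonzero element $f$ of it has no zeros, and so
$|f(w)/f(w_{0})-1|\le|w-w_{0}|/\rho$. Hence $f^{1/p}$ is analytic on the
disc of radius $\rho\,p^{-p/(p-1)}$. By induction, the cover splits over
$|w-w_{0}|<p^{-2j}$, and we have $p^{-2j}\ge r$.

The algebra of the cover is a free module with connection over the Tate
algebra. The Taylor coefficients of its horizontal sections at a point
are the values at this point of elements of the Tate algebra. Their
absolute values at $0$ are at most those at $w_{0}$. Hence the horizontal
sections at $0$ converge for $|w|_{v}<r$. They include the idempotents
that split the cover.
\end{proof}

From now on, $R$ is admissible. The pullback of $\cA$ extends to a
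semi-abelian scheme $\cG$ over $\Delta$, and $L$ extends to a rigidified
line bundle on $\cG$ with $[2]^{*}L\simeq L^{4}$. Both come from the
identity component of the N\'eron model over the line with coordinate
$z^{1/e_{a}}$. We use on $\Delta^{*}$ the function
\[
y=\log(R/|z|_{v})\in(0,\infty).
\]
When $v$ is finite, the harmonic functions on $\Delta^{*}$ are the affine
functions of $y$, and those on $\Delta$ are the constants. The value of a
quadratic form $Y$ at a vector $\chi$ is denoted by $Y[\chi]$, and the
dual form by $Y^{-1}$.

\begin{prop}\label{prop:unif}
There is an analytic extension $0\to\T\to G\xrightarrow{q}B\to0$ over
$\Delta$ of an abelian scheme by a split torus with character lattice
$X$, together with a homomorphism $\trop\colon G\to X_{\R}^{\vee}$
extending $-\log|\cdot|_{v}$ on $\T$, with the following properties.
\begin{enumerate}
\item\label{it:cover} There is a surjective \'etale homomorphism
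$\pi\colon G\to\cG$. Over $\Delta^{*}$, it is a topological covering
whose kernel is a constant lattice $\Lambda$.
\item\label{it:metric} There is a rigidified line bundle $M$ on $B$ and
an isomorphism $\pi^{*}L\simeq q^{*}M$, compatible with the
rigidifications and with $[2]$. There are positive definite quadratic
forms $Y(w)$ on $X_{\R}$ such that, over $\Delta^{*}$, the canonical
metrics satisfy
\begin{equation}\label{eq:metric}
-\log\|\cdot\|_{L}=-\log\|\cdot\|_{M}+\tfrac12Y^{-1}[\trop].
\end{equation}
\item\label{it:harm} The function $Y$ is harmonic on $\Delta^{*}$. Along
any section of $G$ over $\Delta^{*}$, so are $\trop$ and the logarithm of
the norm of a generator of $q^{*}M$.
\item\label{it:torus} We have $Y=Y_{h}+yN$, with $Y_{h}$ harmonic on
$\Delta$, $N$ constant, and both positive semidefinite. There is a
subtorus $T\subset\T$, mapped isomorphically by $\pi$ onto the maximal
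torus of the central fibre of $\cG$, such that $\ker(N)$ is spanned by
the characters that are trivial on $T$.
\end{enumerate}
\end{prop}

\begin{proof}
We first assume that $v$ is Archimedean. The monodromy $\gamma$ on the
first homology group is unipotent. The image of $\gamma-1$ is isotropic,
and its orthogonal is the group of invariants. Choose a primitive
Lagrangian sublattice $W$ between these two. Its elements extend to
periods of $\cG$ over $\Delta$, and a basis of $W$ is a basis of the Lie
algebra of every fibre. Take $G=\operatorname{Lie}(\cG)/W=\T\times\Delta$
and $B=0$.

The polarization gives an injection $\phi\colon\Lambda\to X$ with finite
cokernel, and $Y$ is defined by
\begin{equation}\label{eq:Y}
Y[\phi(\omega)]=\langle\phi(\omega),\trop(\omega)\rangle\qquad
(\omega\in\Lambda).
\end{equation}
Since $L$ is a square, the classical theory of theta functions gives a
trivialization of $\pi^{*}L$ over $\Delta^{*}$ that is compatible with
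$[2]$ and satisfies \eqref{eq:metric}. Compare it with any holomorphic
trivialization over $\Delta$. By the compatibility with $[2]$ and Tate's
telescoping sum, their ratio and its inverse are bounded on the compact
torus as $w\to0$. Hence it extends over $\Delta$. The functions in
\eqref{it:harm} are built from logarithms of absolute values of
holomorphic units, and so they are harmonic.

We now assume that $v$ is finite. The objects to be constructed are
canonical, so it is enough to work over a closed disc
$\D\subset\Delta$ centred at $0$, and over a finite extension of $K_{v}$.
This disc lifts to the algebraic curve trivializing $A[\ell]$. Over that
curve, $(A\times A^{\vee})^{4}$ has a principal polarization and a level
$\ell$ structure. By \cite[IV.6.7]{FC90} it extends to a semi-abelian
scheme on some model of the curve, and by \cite[I.2.7]{FC90} so does its
direct factor $A$. After a finite extension and a refinement, we may
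assume that this model is strictly semistable and that $\D$ is the tube
of an open subset $Z$ of its special fibre. Then $Z$ is a tree of
rational curves.

We claim that the toric rank is constant on $Z$. The geometric monodromy
group of the $\ell$-adic Tate module over $\Delta^{*}$ is a pro-$\ell$
group. Galois covers of an annulus of degree prime to $p$ are of Kummer
type \cite[Theorem 6.3.5]{Ber93}. So this group is generated by the
inertia at $w=0$, and it is unipotent. Let $\Gamma$ be a component of
$Z$. The Tate module of the semi-abelian variety over the generic point
of $\Gamma$ is a submodule of that of $A$. Hence the Galois group of
$\overline{\F}_{p}(\Gamma)$ acts unipotently on the characters of its
toric part and on the Tate module of its abelian part. The first action
has finite image, and the second one is semisimple by
\cite[Corollaire 3.4.13]{Del80}. Thus both are trivial.

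By the criterion of N\'eron--Ogg--Shafarevich, this abelian part has good
reduction on $\Gamma$. The toric part extends to a subtorus over $\Gamma$
\cite[I.2.9]{FC90}, and semi-abelian extensions are unique. So the toric
rank is constant on $\Gamma$, which proves the claim. Since $Z$ is a
tree, the character group is constant on $Z$, and the same holds for the
dual variety. By the Lang--N\'eron theorem, the abelian part is moreover
isogenous to a constant one on each component.

We can thus apply \cite[Chapters II and III]{FC90} on the formal affine
open subsets of the completion along $Z$, and glue. This gives the
Raynaud extension $G$ of a formal abelian scheme $B$, the formal line
bundle $M$, the lattice $\Lambda$ and the map $\phi$. The scheme $\cG$ is
the quotient of $G$ by $\Lambda$ in the sense of Mumford \cite{Mum72}.
This quotient is formed over the whole base, including $w=0$. Passing to
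generic fibres, we obtain \eqref{it:cover} and the isomorphism in
\eqref{it:metric}, see also \cite{BL91}. The map $\trop$ is defined by
the formal metrics of the line bundles $\cO_{\chi}$, $\chi\in X$, that
describe the torsor $G\to B$. Formula \eqref{eq:metric}, with $Y$ as in
\eqref{eq:Y}, is the usual description of the canonical metric
\cite[\S~4]{Gub10}.

Consider a section of $G$ over a closed annulus in $\D\setminus\{0\}$.
Its image in $B$ extends to a semistable formal model of this annulus.
Each projective component of this model is a rational curve, over which
$B$ is isogenous to a constant abelian variety defined over
$\overline{\F}_{p}$. So the section is torsion on this component, and the
pullbacks of $M$ and of the $\cO_{\chi}$ have degree zero there. By the
slope formula, the logarithms of the norms of their generators are
harmonic in the interior of the annulus. This applies in particular to
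the sections in $\Lambda$, and proves \eqref{it:harm}.

At any place, $Y[\chi]$ is a nonnegative harmonic function on
$\Delta^{*}$. The decomposition in \eqref{it:torus} is immediate for $v$
finite. For $v$ Archimedean, it follows from B\^ocher's theorem and the
minimum principle. The form $N$ records the orders at $w=0$ of the
periods. Up to a positive factor, it therefore gives the logarithm of the
monodromy of $G/\Lambda$. By \cite[Expos\'e IX]{SGA7}, the image of this
logarithm is the rational Tate module of the maximal torus of the central
fibre. This proves the last statement.
\end{proof}

Let $V=X_{\R}/\ker(N)$ be the space of real characters of $T$. The form
$N$ is positive definite on $V$. We denote by $Q(w)$ and $Q_{0}$ the
quotient forms on $V$ of $Y(w)$ and of $Y_{0}=Y_{h}(0)$, obtained by
minimizing over the cosets of $\ker(N)$.

\begin{defn}
The \emph{depth} of the admissible disc of centre $a$ and radius $R$ is
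the nonnegative real number $\eta=\tr(N^{-1}Q_{0})$.
\end{defn}

If $a\notin\Sigma$, then $V=0$ and so $\eta=0$.

\begin{exmpl}\label{exm:tate}
Let $A$ be an elliptic curve with multiplicative reduction at $a$ and
Tate parameter $\alpha z^{n}+\cdots$. Then
$\eta=\log(1/R)-\frac1n\log|\alpha|_{v}$.
\end{exmpl}

Put $\kappa(y)=\coth(y/2e_{a})$ if $v$ is Archimedean and $\kappa(y)=1$
otherwise. Harnack's inequality for $Y_{h}$ gives
\begin{equation}\label{eq:harnack}
\kappa(y)^{-1}(Y_{0}+yN)\le Y\le\kappa(y)(Y_{0}+yN).
\end{equation}
The same inequalities hold between $Q$ and $Q_{0}+yN$.

The section $P$ extends to a section of $\cG$. It lifts to $G$ near
$w=0$, through any given preimage of its central value. By Proposition
\ref{prop:unif}\eqref{it:cover}, this lift extends to a section
$\widetilde P$ over $\Delta$. The function $H=\trop(\widetilde P)$ is
harmonic on $\Delta$.

\begin{prop}\label{prop:drop}
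For an admissible disc of centre $a$, radius $R$ and depth $\eta$,
\[
m_{v}(a,R)-m_{v}(a,0)\le(10\,\epsilon_{v}e_{a}+4\eta)\,D.
\]
Moreover, if $H(0)$ vanishes on $\ker(N)$, then the mean of $Y^{-1}[H]$
on the circle $|w|_{v}=\rho$ tends to $0$ with $\rho$.
\end{prop}

\begin{proof}
The form $Y_{0}$ is positive definite on $\ker(N)$. So there is
$\chi\in\ker(N)$ such that $H(0)-Y_{0}\chi$ vanishes on $\ker(N)$.
Replacing $H$ by $H-Y_{h}\chi$ changes $Y^{-1}[H]$ by the harmonic
function $Y_{h}[\chi]-2\langle\chi,H\rangle$. Thus we may assume that
$H(0)\in V^{\vee}$. By Proposition \ref{prop:unif}, the function
$\psi_{v}-\frac12Y^{-1}[H]$ is harmonic on $\Delta^{*}$.

Let $f(y)$ and $\Phi(y)$ be the means of $\frac12Y^{-1}[H]$ and of
$\frac12(Y_{0}+yN)^{-1}[H]$ on the circle of $\Delta^{*}$ corresponding to
$y$. By \eqref{eq:harnack}, $\kappa^{-1}\Phi\le f\le\kappa\Phi$. Since
$H-H(0)$ has mean zero, we have $\Phi=\Phi_{0}+\Phi_{1}$, where
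$\Phi_{1}$ is the mean of $\frac12(Y_{0}+yN)^{-1}[H-H(0)]$ and
\[
\Phi_{0}(y)=\tfrac12(Q_{0}+yN)^{-1}[H(0)]
=\sum_{j}\frac{\beta_{j}}{y+\eta_{j}}.
\]
Here $\beta_{j}\ge0$, and the $\eta_{j}\in[0,\eta]$ are the eigenvalues
of $N^{-1}Q_{0}$. If $v$ is finite, then $\Phi_{1}=0$. If $v$ is
Archimedean, the quadratic means of a harmonic function vanishing at the
origin decay at least like $|w|^{2}$. Hence, for $x\ge0$,
\begin{equation}\label{eq:decay}
\Phi_{0}(y+x)\le\frac{y+\eta}{y+\eta+x}\,\Phi_{0}(y),\qquad
\Phi_{1}(y+x)\le\exp(-2x/e_{a})\,\Phi_{1}(y).
\end{equation}
In particular $f(y)\to0$ as $y\to\infty$, which is the second statement.

The difference $m_{v}(a,R\exp(-y))-f(y)$ is affine in $y$, and it is
$o(y)$ by Proposition \ref{prop:potential}\eqref{it:o}. So it is
constant, and
\[
f(y)=m_{v}(a,R\exp(-y))-m_{v}(a,0).
\]
By Proposition \ref{prop:potential}\eqref{it:slope}, the slopes of $f$
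lie in $[-D,0]$.

If $v$ is finite, then $f=\Phi_{0}$ and
$f(y)\le(y+\eta)|f'(y)|\le(y+\eta)D$. We conclude by letting $y\to0$.

If $v$ is Archimedean, take $y=2e_{a}$ and $x=2(y+\eta)$. Then
\eqref{eq:decay} gives $\Phi(y+x)\le\Phi(y)/3$, whereas
$\kappa(y)\kappa(y+x)\le\coth(1)\coth(3)<3/2$. Hence
$f(y+x)\le f(y)/2$, and so
\[
f(y)\le2\big(f(y)-f(y+x)\big)\le2xD=(8e_{a}+4\eta)D.
\]
Passing from the radius $R\exp(-y)$ to the radius $R$ adds at most
$2e_{a}D$.
\end{proof}

\section{The product formula and the depths}\label{sec:depth}

In Example \ref{exm:tate}, the product formula for $\alpha$ shows that
the sum of the depths over all places depends only on the radii. In this
section, we extend this fact, as an inequality, to an arbitrary
degeneration.

\begin{thm}\label{thm:depth}
Let $\sigma\in\Sigma$ be a finite point. For each $v$, let
$\exp(-\delta_{v})$ be an admissible radius at $\sigma$, with
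$\delta_{v}\ge0$ and $\delta_{v}=0$ for almost all $v$. Let $\eta_{v}$ be
the corresponding depth. Then
\[
\sum_{v}n_{v}\eta_{v}\le g\sum_{v}n_{v}\delta_{v}.
\]
\end{thm}

\begin{proof}
Set $z=t-\sigma$. Let $T$ be the maximal torus of the central fibre of
the semi-abelian scheme $\cG$ over $K[[z^{1/e_{\sigma}}]]$. We may assume
that $T$ is split and nontrivial. At each place, we identify it with the
torus in Proposition \ref{prop:unif}\eqref{it:torus}. The forms $N$ and
$Q_{0}$ at $v$ are then forms $N_{v}$ and $Q_{0,v}$ on a fixed space $V$.

We first construct series that do not depend on the place. By
Proposition \ref{prop:unif}\eqref{it:metric}, the restriction of
$\pi^{*}L$ to $T\times\Delta$ has a trivialization $\tau$ that is
rigidified and compatible with $[2]$. Expand
\begin{equation}\label{eq:fourier}
\pi^{*}\theta_{i}=\Big(\sum_{\chi}a_{i,\chi}\,u^{\chi}\Big)\tau
\qquad\text{on }T\times\Delta^{*},
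\end{equation}
where $\chi$ ranges over the characters of $T$. The coefficients are
analytic on $\Delta^{*}$ and meromorphic at the origin.

By the rigidity of tori \cite[Expos\'e IX, \S~3]{SGA3}, the formal
completion of $\pi|_{T\times\Delta}$ at the origin is the unique lift of
the inclusion of $T$. It is therefore defined over
$K[[z^{1/e_{\sigma}}]]$. The formal completion of $\tau$ is also unique.
Indeed, two choices differ by a unit $f$ with $f(1)=1$ and
$f(u^{2})=f(u)^{4}$. The reduction of $f$ is a character, hence trivial.
A first nonzero coefficient of $f-1$ would then be a Laurent polynomial
with $f_{1}(u^{2})=4f_{1}(u)$, which is impossible. Applying this
uniqueness to the conjugates under $\operatorname{Aut}(\C/K)$ at an
Archimedean place, we see that $\tau$ is defined over
$K[[z^{1/e_{\sigma}}]]$ too. Thus the $a_{i,\chi}$ are elements of
$K(\!(z^{1/e_{\sigma}})\!)$, the same for all $v$. We denote by
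$\nu_{i}(\chi)$ their orders with respect to $z$.

We next bound these series. By \eqref{eq:metric}, we have
$\log\|\tau(u)\|_{v}=-\frac12Q^{-1}[\trop(u)]$. So \eqref{eq:ST} and
Cauchy's inequality on the set $\trop(u)=\mu$ give
\[
\log|a_{i,\chi}|_{v}\le c\,\lambda_{v}+c_{v}+\langle\chi,\mu\rangle
+\tfrac12Q^{-1}[\mu]
\]
for all $\mu\in V^{\vee}$. Taking $\mu=-Q\chi$ and using
\eqref{eq:harnack}, we obtain
\begin{equation}\label{eq:gauss}
\log|a_{i,\chi}|_{v}\le c\,\lambda_{v}+c_{v}
-\frac{(Q_{0,v}+yN_{v})[\chi]}{2\kappa(y)}\qquad
\text{for }|z|_{v}=\exp(-\delta_{v}-y).
\end{equation}
As $y\to\infty$, we have $\lambda_{v}=y+O(1)$ and $y(\kappa(y)-1)\to0$.
Hence
\begin{equation}\label{eq:order}
\nu_{i}(\chi)\ge\tfrac12N_{v}[\chi]-c.
\end{equation}

We now show that \eqref{eq:order} is almost an equality for many
characters. For a cocharacter $\mu$ of $T$, set
\[
o(\mu)=\min_{i,\chi}\big(\nu_{i}(\chi)+\langle\chi,\mu\rangle\big).
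\]
This minimum exists by \eqref{eq:order}. At the point $u=z^{\mu}$ of $T$,
the series in \eqref{eq:fourier} is $O(|z|_{v}^{o(\mu)})$, whereas
$\log\|\tau\|_{v}=-\frac y2N_{v}^{-1}[\mu]+O(1)$. Hence the lower bound
for $\max_{i}\|\theta_{i}\|_{v}$ in \eqref{eq:ST} implies that
\begin{equation}\label{eq:min}
o(\mu)+\tfrac12N_{v}^{-1}[\mu]
=\min_{i,\chi}\Big(\nu_{i}(\chi)-\tfrac12N_{v}[\chi]
+\tfrac12N_{v}[\chi+N_{v}^{-1}\mu]\Big)\le c.
\end{equation}
By \eqref{eq:order}, this quantity is also at least $-c$. Since $o(\mu)$
does not depend on $v$, neither does $N_{v}$, and we denote it by $N$.

Fix $\mu$ and put $\chi=-N^{-1}\mu\in V$. For $k\ge1$, let
$(i_{k},\chi_{k})$ attain the minimum in \eqref{eq:min} for the
cocharacter $k\mu$. By \eqref{eq:order} and \eqref{eq:min},
\[
\chi_{k}=k\chi+O(1),\qquad
\nu_{i_{k}}(\chi_{k})\le\tfrac12N[\chi_{k}]+c.
\]
Let $\alpha_{k}\in K^{\times}$ be the leading coefficient of
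$a_{i_{k},\chi_{k}}$. Cauchy's inequality and \eqref{eq:gauss} give, for
each fixed $y>0$,
\[
\limsup_{k\to\infty}\frac{2\log|\alpha_{k}|_{v}}{k^{2}}\le
(\delta_{v}+y)N[\chi]-\frac{(Q_{0,v}+yN)[\chi]}{\kappa(y)}.
\]
Letting $y\to\infty$, we get
\begin{equation}\label{eq:limsup}
\limsup_{k\to\infty}\frac{2\log|\alpha_{k}|_{v}}{k^{2}}\le
(\delta_{v}N-Q_{0,v})[\chi].
\end{equation}

Outside a finite set $\mathfrak S_{0}$ of places, we have
$\delta_{v}=c_{v}=0$ and $\lambda_{v}=y$ on the disc. At these places,
\eqref{eq:gauss} gives
$\log|\alpha_{k}|_{v}\le(\nu_{i_{k}}(\chi_{k})+c)y$ for all $y>0$, and so
$|\alpha_{k}|_{v}\le1$. By the product formula,
$\sum_{v\in\mathfrak S}n_{v}\log|\alpha_{k}|_{v}\ge0$ for every finite
set $\mathfrak S\supset\mathfrak S_{0}$. Together with
\eqref{eq:limsup}, this shows that the quadratic form
\[
\sum_{v\in\mathfrak S}n_{v}(\delta_{v}N-Q_{0,v})
\]
is nonnegative on a lattice of $V$, hence on $V$. Taking its trace with
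respect to $N$ gives
$\sum_{v\in\mathfrak S}n_{v}\eta_{v}\le\dim(T)\sum_{v}n_{v}\delta_{v}$.
The result follows, since $\mathfrak S$ is arbitrary and $\dim(T)\le g$.
\end{proof}

\section{Variation of the canonical height}\label{sec:variation}

We can now prove our main result and derive the specialization theorem
from it. We keep the notation in \S~\ref{sec:heights}, and we denote by
$C$ the constant in \eqref{eq:C}.

\begin{thm}\label{thm:main}
Let $A$ be an abelian variety of dimension $g$ over $\Qbar(t)$ with good
reduction outside $\Sigma$, equipped with an ample symmetric line bundle.
For all $P\in A(\Qbar(t))$ and $b\in\P^{1}(\Qbar)\setminus\Sigma$,
\[
-C\,\hh_{\geo}(P)\le\hh(P(b))-\hh_{\geo}(P)\h(b)-\hh_{\ari}(P)
\le\log(2)\,\hh_{\geo}(P).
\]
\end{thm}

\begin{proof}
By Proposition \ref{prop:potential}\eqref{it:sum}, we have to bound the
functions $E_{v}$. We first consider a point $b\notin\Sigma$, algebraic
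over $K_{v}$, with $|b|_{v}\le1$. Then $E_{v}(b)=\psi_{v}(b)-m_{v}(0,1)$.
By Proposition \ref{prop:potential},
\[
\psi_{v}(b)\le m_{v}(b,1)\le m_{v}(0,1)+\epsilon_{v}\log(2)D.
\]
By symmetry, $E_{v}\le\epsilon_{v}\log(2)D$ also holds for $|b|_{v}>1$.
This proves the upper bound.

For the lower bound, let $\sigma$ and $\sigma'$ range over the finite
points of $\Sigma$, and put
\[
\delta_{\sigma,v}=\varpi_{v}+\sum_{\sigma'\ne\sigma}
\log^{+}\frac{1}{|\sigma-\sigma'|_{v}}.
\]
By Lemma \ref{lem:split}, the radius $\exp(-\delta_{\sigma,v})$ is
admissible at $\sigma$. Let $\eta_{\sigma,v}$ be the corresponding depth,
and set
\[
\gamma_{v}=\epsilon_{v}(13+10e)+\varpi_{v}
+\sum_{\sigma}(\delta_{\sigma,v}+4\eta_{\sigma,v}).
\]
We claim that $E_{v}(b)\ge-\gamma_{v}D$ for $|b|_{v}\le1$.

Let $r=\min(1,\min_{\sigma}|b-\sigma|_{v})$. The radius
$r\exp(-\varpi_{v})$ is admissible at $b$, with depth zero. By
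Propositions \ref{prop:drop} and \ref{prop:potential}\eqref{it:slope},
\[
\psi_{v}(b)\ge m_{v}(b,r)-(10\epsilon_{v}+\varpi_{v})D.
\]
If $r=1$, the claim follows from Proposition
\ref{prop:potential}\eqref{it:shift}. Otherwise, $r=|b-\sigma|_{v}<1$ for
some $\sigma$. The same two propositions give
\begin{align*}
m_{v}(b,r)&\ge m_{v}(\sigma,r)-\epsilon_{v}D
\ge m_{v}(\sigma,0)-\epsilon_{v}D,\\
m_{v}(\sigma,0)&\ge m_{v}(\sigma,1)
-(\delta_{\sigma,v}+10\epsilon_{v}e+4\eta_{\sigma,v})D,\\
m_{v}(\sigma,1)&\ge m_{v}(b,1)-\epsilon_{v}D
\ge m_{v}(0,1)-2\epsilon_{v}D.
\end{align*}
Adding up these inequalities proves the claim.

Since $\h(\sigma-\sigma')\le\h(\sigma)+\h(\sigma')+\log2$, it follows
from \eqref{eq:wild} that
\[
\sum_{\sigma}\sum_{v}n_{v}\delta_{\sigma,v}\le2s\h(\Sigma)+s^{2}
+100\,s\,e\,g^{2}.
\]
By Theorem \ref{thm:depth},
\[
\sum_{v}n_{v}\gamma_{v}\le123\,e\,g^{2}
+5g\big(2s\h(\Sigma)+s^{2}+100\,s\,e\,g^{2}\big)\le\frac{C-1}{2}.
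\]
The coordinate $1/t$ gives constants $\gamma_{v}'\ge0$ satisfying the
same bound, and such that $E_{v}(b)\ge-\gamma_{v}'D$ for $|b|_{v}\ge1$.
By continuity, we conclude that
\begin{equation}\label{eq:local}
E_{v}\ge-(\gamma_{v}+\gamma_{v}')D\ \text{ everywhere, with }\
\sum_{v}n_{v}(\gamma_{v}+\gamma_{v}')\le C-1.
\end{equation}
This proves the lower bound.
\end{proof}

\begin{cor}\label{cor:inj}
With notation as above, the specialization map
$A(\Qbar(t))\to\cA_{b}(\Qbar)$ is injective for every $b\in\Qbar$ with
$\h(b)>C$.
\end{cor}

\begin{proof}
Such a point is not in $\Sigma$, because $C>\h(\Sigma)$. Suppose that
$P(b)=0$. Since $\hh_{\ari}(P)\ge0$, Theorem \ref{thm:main} gives
$(\h(b)-C)\,\hh_{\geo}(P)\le0$, and so $\hh_{\geo}(P)=0$. By the
Lang--N\'eron theorem \cite[Chapter 6]{Lan83}, a multiple of $P$ comes
from the $\Qbar(t)/\Qbar$-trace of $A$. This trace maps to $\cA_{b}$ with
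finite kernel. Hence $P$ is a torsion point, and specialization is
injective on torsion in characteristic zero.
\end{proof}

In particular, for given $g$ and $\Sigma$, only finitely many parameters
of bounded degree are exceptional for at least one abelian variety.

\begin{rem}
The bound has to grow at least linearly in $\h(\Sigma)$. Indeed, take any
family with an exceptional parameter $b$, and translate it by a large
integer $n$. The exceptional parameter $b+n$ has height $\log n+O(1)$,
and the new set of bad fibres has height at most $s\log n+O(1)$.
\end{rem}

The uniformity in $A$ allows us to specialize over purely transcendental
extensions, one variable at a time. We denote by $\h(F)$ the projective
height of the vector of coefficients of a polynomial $F$.

\begin{cor}\label{cor:several}
There is an effectively computable constant $c(g,d,n)$ with the following
property. Let $F\in\Qbar[t_{1},\dots,t_{n}]$ be nonzero of degree at most
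$d$, and $\cA$ an abelian scheme of relative dimension $g$ over the open
set $F\ne0$. Let $b\in\Qbar^{n}$ satisfy
\[
\h(b_{i})\ge c(g,d,n)\Big(1+\h(F)+\sum_{j>i}\h(b_{j})\Big)\qquad
(i=1,\dots,n).
\]
Then $F(b)\ne0$, and the specialization map
$\cA(\Qbar(t_{1},\dots,t_{n}))\to\cA_{b}(\Qbar)$ is injective.
\end{cor}

\begin{proof}
Let $\zeta$ be an $(n-1)$-tuple of roots of unity with
$F(\zeta,t_{n})\not\equiv0$. The sum of the heights of the roots of this
polynomial is at most $\h(F)+O_{d,n}(1)$. So, for a suitable
$c(g,d,n)$, we have $F(\zeta,b_{n})\ne0$, and Corollary \ref{cor:inj}
applies at $b_{n}$ to the restriction of $\cA$ to the line given by
$\zeta$. These lines are Zariski dense. Hence a section that vanishes on
the hyperplane $t_{n}=b_{n}$ vanishes identically. The restriction of $F$
to this hyperplane has height at most $\h(F)+d\h(b_{n})+O_{d,n}(1)$, and
we conclude by induction on $n$.
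\end{proof}

Theorem \ref{thm:main} also shows that
$\hh_{\ari}(P)\le C\,\hh_{\geo}(P)$ as soon as $P$ has one torsion value.
A sufficiently degenerate fibre has the same effect on all the sections.
We say that $A$ has \emph{no abelian part} at a point if the identity
component of the fibre of its N\'eron model at this point is affine.

\begin{thm}\label{thm:upper}
Suppose that $A$ has no abelian part at some point of $\Sigma$. Then, for
all $P\in A(\Qbar(t))$ and $b\in\P^{1}(\Qbar)\setminus\Sigma$,
\[
\hh_{\ari}(P)\le(C-1)\,\hh_{\geo}(P)\quad\text{and}\quad
\big|\hh(P(b))-\hh_{\geo}(P)\h(b)\big|\le C\,\hh_{\geo}(P).
\]
\end{thm}

\begin{proof}
Replacing $t$ by $1/t$ if needed, we may assume that this point $\sigma$
is finite. We use the notation in the proof of Theorem \ref{thm:depth}.
The identity component of the N\'eron model maps to $\cG$ after base
change, and its fibre at $\sigma$ maps into $T$ because it is connected
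and affine. So the central value of $P$ in $\cG$ is a point
$u_{0}\in T(K)$.

Let $\xi'$ be an algebraic generator of $P^{*}L$ near $z^{1/e_{\sigma}}=0$
whose central value is $\tau(u_{0})$. At each place, choose the lift
$\widetilde P$ through $u_{0}$. Then $\|\xi'\|_{M}$ tends to $1$ at the
origin, and $H(0)=\trop(u_{0})$ vanishes on $\ker(N)$. By
\eqref{eq:metric} and Proposition \ref{prop:drop}, the means of
$\log\|\xi'\|_{v}$ on small circles tend to $0$. Let $\beta\in K^{\times}$
be the leading coefficient of $\xi/\xi'$. Since $m_{v}(\sigma,0)$ is
finite, we deduce that
\[
m_{v}(\sigma,0)=-\log|\beta|_{v}
+\sum_{\sigma'\ne\sigma,\infty}a_{\sigma'}\log|\sigma-\sigma'|_{v}.
\]
Hence $\sum_{v}n_{v}m_{v}(\sigma,0)=0$. On the other hand, averaging
\eqref{eq:local} on small circles around $\sigma$ gives
\[
m_{v}(\sigma,0)-m_{v}(0,1)\ge-(\gamma_{v}+\gamma_{v}')D.
\]
Summing over $v$, we obtain the first inequality. The second one follows
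from it and from Theorem \ref{thm:main}.
\end{proof}

\begin{exmpl}
Let $A$ be a non-constant elliptic curve over $\Qbar(t)$. It has a bad
fibre, which has no abelian part, and we have $e\le6$. Thus every section
satisfies
\[
\big|\hh(P(b))-\hh_{\geo}(P)\h(b)\big|\le
20s\big(\h(\Sigma)+s+420\big)\,\hh_{\geo}(P).
\]
\end{exmpl}

\section{Base curves of arbitrary genus}\label{sec:curves}

In this section, we transfer Theorem \ref{thm:upper} to an arbitrary base
curve, by restriction of scalars and the arithmetic Hodge index theorem.

Let $F\in\Qbar[t,t']$ be irreducible, with both partial degrees between
$1$ and $d$. Let $S$ be the smooth projective model of the curve $F=0$,
and $n\le d$ the degree of $t\colon S\to\P^{1}$. We denote by $\m(F)$ the
weighted sum over all places of the logarithmic Mahler measures of $F$,
understood as Gauss norms at the finite places.

Let $A$ be an abelian variety of dimension $g$ over $\Qbar(S)$, equipped
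with an ample symmetric line bundle. Geometric heights are now degrees on
$S$. Let $\Sigma\subset\P^{1}(\Qbar)$ be a finite set containing
$\infty$, the zeros of the resultant of $F$ and $\partial F/\partial t'$
with respect to $t'$, and the values of $t$ at the points of bad
reduction of $A$. Let $C$ be the constant in \eqref{eq:C}, with $ng$ in
place of $g$ and $6^{ng}$ in place of $e$.

\begin{thm}\label{thm:curve}
Suppose that $A$ has no abelian part at the poles of $t$. Let
$x\in S(\Qbar)$ with $b=t(x)\notin\Sigma$. Then, for all
$P\in A(\Qbar(S))$,
\[
\Big|\hh(P(x))-\hh_{\geo}(P)\frac{\h(b)}{n}\Big|\le
\Big(3C+8\sqrt{d^{3}C(\h(b)+\m(F)+1)}\Big)\hh_{\geo}(P).
\]
In particular, the specialization map at $x$ is injective whenever
\[
\h(b)\ge200\,d^{5}C+\m(F)+1.
\]
\end{thm}

\begin{proof}
Set $D=\hh_{\geo}(P)$. The restriction of scalars of $A$ to $\Qbar(t)$
has dimension $ng$ and good reduction outside $\Sigma$. N\'eron models
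commute with restriction of scalars, and so it has no abelian part at
$\infty$. By Theorem \ref{thm:upper},
\begin{equation}\label{eq:fibre}
\Big|\sum_{t(x')=b}\hh(P(x'))-D\h(b)\Big|\le CD\qquad(b\notin\Sigma).
\end{equation}
It remains to bound each term of this sum from above.

We use the intersection theory of integrable adelic line bundles on $S$
\cite{Zha95}. Let $\overline H$ and $\overline H'$ be the pullbacks by
$t$ and $t'$ of $\cO(1)$ with its canonical metric. Then
$\overline H^{2}=0$ and $\overline H\cdot\overline H'=\m(F)$. Every
integrable $\overline M$ decomposes as
\[
\overline M=\frac{\deg(M)}{n}\,\overline H
+\frac{\overline M\cdot\overline H}{n}+\overline M_{0},
\]
where a real number stands for a constant metric of that height. The
class $\overline M_{0}$ has degree zero and is orthogonal to
$\overline H$. By the Hodge index theorem \cite{YZ17},
$|\overline M|=(-\overline M_{0}^{2})^{1/2}$ is a seminorm. If
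$\overline M$ is nef, then $\overline M^{2}\ge0$, that is,
\begin{equation}\label{eq:hodge}
|\overline M|^{2}\le2\deg(M)\,\overline M\cdot\overline H/n.
\end{equation}
For such an $\overline M$, intersecting with the divisor of $t-b$ also
gives
\begin{equation}\label{eq:crude}
\sum_{t(x')=b}\h_{\overline M}(x')\le\overline M\cdot\overline H
+\deg(M)(\h(b)+\log2).
\end{equation}

Put
\[
\operatorname{dist}_{v}(\alpha,\beta)=
\frac{|\alpha-\beta|_{v}}
{2^{\epsilon_{v}}\max(1,|\alpha|_{v})\max(1,|\beta|_{v})}\le1.
\]
Since $b\notin\Sigma$, the nonnegative functions
\[
-\log\max\big(\operatorname{dist}_{v}(t,b),
\operatorname{dist}_{v}(t',t'(x))\big)
\]
are Green functions for the divisor $x$. Let $\overline x$ be the
resulting adelic divisor. Bounding these functions by
$-\log\operatorname{dist}_{v}(t,b)$, we get
\begin{equation}\label{eq:xH}
0\le\overline x\cdot\overline H\le\h(b)+n\log2.
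\end{equation}

Set $h_{1}=\max(\h(b),\h(t'(x)))+\log2$. The four sections
\[
t-b,\quad(t-b)t',\quad t'-t'(x),\quad(t'-t'(x))t
\]
generate $H+H'-x$, and the metric of
$\overline H+\overline H'-\overline x$ is given by their weighted
maximum. Hence $\overline H+\overline H'-\overline x+h_{1}$ is nef. By
\eqref{eq:crude} applied to $\overline H'$, we have
$h_{1}\le\m(F)+d\h(b)+2d$. Applying \eqref{eq:hodge} to this nef class
and to $\overline H'$, we obtain
\begin{equation}\label{eq:xnorm}
|\overline x|\le2\sqrt{4d(\m(F)+h_{1})}
\le\sqrt{32}\,d\sqrt{\h(b)+\m(F)+1}.
\end{equation}

Let $\overline L_{k}$ be $4^{-k}$ times the pullback of the canonical
$\cO(1)$ by the map from $S$ to a projective space given by $2^{k}P$. It
is nef, and its degree tends to $D$. By the analogue of \eqref{eq:ST}
over $t^{-1}(U)$, its height function tends to $\hh(P(\cdot))$, uniformly
on the points of $t^{-1}(U)$ where $\h(t)$ is bounded. By the
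equidistribution of roots of unity, $\overline L_{k}\cdot\overline H$ is
a limit of averages of the sums $\sum_{t(x')=\zeta}\h_{\overline
L_{k}}(x')$ over roots of unity $\zeta$. So \eqref{eq:fibre} and
\eqref{eq:hodge} give
\[
\limsup_{k}\overline L_{k}\cdot\overline H\le CD,\qquad
\limsup_{k}|\overline L_{k}|\le D\sqrt{2C/n}.
\]
The Green functions of $\overline x$ are nonnegative, and so
\[
\h_{\overline L_{k}}(x)\le\overline L_{k}\cdot\overline x\le
\deg(L_{k})\frac{\overline x\cdot\overline H}{n}
+\frac{\overline L_{k}\cdot\overline H}{n}
+|\overline L_{k}|\,|\overline x|.
\]
Letting $k\to\infty$ and using \eqref{eq:xH} and \eqref{eq:xnorm}, we get
$\hh(P(x))\le(\h(b)/n+E)D$, with
\[
E=\log2+\frac Cn+8d\sqrt{\frac{C(\h(b)+\m(F)+1)}{n}}.
\]
The same bound holds for the other $n-1$ points of the fibre. Then
\eqref{eq:fibre} gives $\hh(P(x))\ge(\h(b)/n-C-(n-1)E)D$. Since $n\le C$
and $n\le d$, the first statement follows.

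Under the hypothesis of the second statement, the error factor is less
than $\h(b)/n$. So $P(x)=0$ implies $D=0$, and we conclude as in the
proof of Corollary \ref{cor:inj}.
\end{proof}

\begin{rem}
By the Riemann--Roch theorem, any point of $S$ is the only pole of some
function $t$. Hence Theorem \ref{thm:curve} applies to every abelian
variety over $\Qbar(S)$ having one fibre with no abelian part. This
includes all the elliptic surfaces with a singular fibre.
\end{rem}

\end{document}
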